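# Springer and Deligne–Langlands correspondences for all rooted representations, with the exact range of parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Antor proved by explicit computation that the exotic nilcone of $F_4$ has finitely many orbits and carries a Springer correspondence. He deduced a Deligne–Langlands classification for the two-parameter affine Hecke algebra of type $F_4$ at positive real central characters. We prove finiteness and the Springer correspondence for every rooted representation of every reductive group, in any characteristic and without case analysis. We then prove the Deligne–Langlands classification at all central characters whenever the finite parahoric subalgebras are semisimple, and we show that this condition is necessary. It allows most roots of unity, and we make it explicit for $F_4$ and $G_2$.

## 1. Introduction

### 1.1 Setting

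Let $G$ be a connected reductive group over an algebraically closed field $k$. Fix a maximal torus and a Borel subgroup $T\subset B$. Write $X=X^*(T)$, and let $\Phi$ be the root system, $\Phi^-$ the roots of $B$, and $W$ the Weyl group.

Following [An1], a direct sum of $G$-modules $V=\bigoplus_{i\in I}V_i$ is *rooted* if its nonzero weights are the roots, each with multiplicity one. Examples are $\mathfrak g$, $\mathfrak g^*$, and the exotic module $\mathfrak g_s\oplus\mathfrak g/\mathfrak g_s$. The last exists for $B_n,C_n,F_4$ in characteristic 2 and for $G_2$ in characteristic 3. Put
$$V^-=\bigoplus_{\alpha\in\Phi^-}V_\alpha,\qquad \mathfrak N(V)=G\cdot V^-,\qquad \mathcal B_x=\{gB\in G/B: x\in gV^-\}.$$

In statements about Hecke algebras we assume that the derived group of $G$ is simply connected. Let $\mathbf q=(q_i)\in(\mathbb C^\times)^I$, and put $q_\alpha=q_i$ if $\alpha$ is a weight of $V_i$. The affine Hecke algebra $\mathcal H_{\mathbf q}$ is generated by $\mathbb C[X]=\bigoplus_\chi\mathbb C\theta_\chi$ and elements $T_\alpha$ for the simple roots $\alpha$. These satisfy the braid relations and
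$$(T_\alpha+1)(T_\alpha-q_\alpha)=0,\qquad \theta_\chi T_\alpha-T_\alpha\theta_{s_\alpha\chi}=(q_\alpha-1)\frac{\theta_\chi-\theta_{s_\alpha\chi}}{1-\theta_{-\alpha}}.$$
It contains the Hecke algebra of the Coxeter group $W\ltimes\mathbb Z\Phi$. The *finite parahoric subalgebras* are the subalgebras $\mathcal H_J$, where $J$ is a set of Coxeter generators that generates a finite group.

Central characters are the orbits $Ws$ with $s\in\operatorname{Hom}(X,\mathbb C^\times)$. For $a=(s,\mathbf q)$ put
$$G^a=\langle T,U_\alpha:\alpha(s)=1\rangle,\qquad V^a=\bigoplus_i\bigoplus_{\chi(s)=q_i}(V_i)_\chi,\qquad \mathcal B^a=\bigcup_{w\in W}G^awB/B,$$
and $\mathcal B^a_x=\mathcal B_x\cap\mathcal B^a$. These are the fixed loci of the group scheme $\hat T_a$ of [An1]. The set of Langlands parameters is
$$\Pi(a)=\{(x,\rho):x\in V^a,\ \rho\in\operatorname{Irr}\pi_0(G^a_x),\ H_*(\mathcal B^a_x)_\rho\ne0\}/G^a .$$

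Let $S^a$ be the direct image to $V^a$ of the constant sheaf on
$$\tilde V^a=\{(b,x):x\in V^a,\ b\in\mathcal B_x^a\}.$$
The simple $\mathcal H_{\mathbf q}$-modules with central character $Ws$ correspond to the simple perverse constituents of $S^a$ ([An1]; we reprove this in §4). We say that **DL holds at $a$** if $(x,\rho)\mapsto IC(G^ax,\rho)$ is a bijection from $\Pi(a)$ onto this set of constituents. As we note in §2, this is equivalent to the existence of any bijection between $\Pi(a)$ and these simple modules.

### 1.2 Previous results

The best results known to me are the following.

* For equal parameters and $V=\mathfrak g$ over $\mathbb C$, the classification is due to Kazhdan and Lusztig [KL] when $q$ is not a root of unity. Xi [Xi] extended it to all $q$ that are not roots of the Poincaré polynomial.
* Lusztig [L1, L2] treated certain special unequal parameters. Kato [K1] treated type $C$ by his exotic geometry, under mild conditions on the parameters. Solleveld [So] gave a non-geometric classification for positive parameters.
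* Antor [An1] proved DL for torsion-free $\langle q_i\rangle$, conditionally on three properties of certain rooted representations: (A1) finitely many nilpotent orbits, (A2) a Springer correspondence, and (A3) vanishing of the odd homology of Springer fibres. He verified them for $G_2$ and expected them in general.
* In [An2] he verified these properties for the exotic module of $F_4$ and deduced DL for positive real $a$. He expected DL for $F_4$ whenever $\langle q_1,q_2\rangle$ is torsion-free.

Even for $V=\mathfrak g$, finiteness in bad characteristic has rested on case analysis, completed by computer in [HS]; see the introduction of [An1].

### 1.3 New results

**Theorem A.** *Let $V$ be any rooted representation of any connected reductive group $G$, in any characteristic. Then $G$ has finitely many orbits on $\mathfrak N(V)$, and there is a Springer bijection*
$$\operatorname{Irr}W\longleftrightarrow\{(x,\rho):x\in\mathfrak N(V),\ \rho\in\operatorname{Irr}\pi_0(G_x),\ H_*(\mathcal B_x)_\rho\neq0\}/G.$$
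*Moreover, $2\dim\mathcal B_x=|\Phi|-\dim Gx$ for all $x\in\mathfrak N(V)$.*

**Theorem B.** *Let $V$ be rooted. If all finite parahoric subalgebras of $\mathcal H_{\mathbf q}$ are semisimple, then DL holds at $(s,\mathbf q)$ for every $s$. This applies in particular if $\langle q_i:i\in I\rangle$ is torsion-free. Conversely, if $k=\bar{\mathbb F}_p$ and DL holds at $(s,\mathbf q)$ for every $s$, then these subalgebras are semisimple.*

Write $[n]_u=1+u+\dots+u^{n-1}$. For an exotic module, $q_1$ is the parameter of the short roots and $q_2$ that of the long roots.

**Corollary C.** *For the exotic module of $F_4$ over $\bar{\mathbb F}_2$, DL holds at all central characters if and only if*
$$[6]_{q_1}[6]_{q_2}(1+q_1^2)\prod_{\pm}(1+q_1^2q_2^{\pm1})(1+q_1^3q_2^{\pm1})(1+q_1q_2^{\pm2})(1+q_1^2q_2^{\pm2})(1+q_1^3q_2^{\pm3})\ne0.$$
*For the exotic module of $G_2$ over $\bar{\mathbb F}_3$, the condition is*
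$$[2]_{q_1}[3]_{q_1}[2]_{q_2}[3]_{q_1q_2}[3]_{q_1/q_2}\neq0.$$

There is also a criterion at a single central character, with no assumption on $\mathbf q$. Write $V^a=E'\oplus E''$, where $E'$ collects the summands with $q_i=1$ and $E''$ the others. Let $\mathcal N'$ be the null cone of $G^a$ on $E'$.

**Theorem D.** *The following are equivalent:*

1. *DL holds at $a$.*
2. *$G^a$ has finitely many orbits on $\mathcal N'\times E''$. (If no $q_i$ equals $1$, this set is $V^a$.)*

*They are implied by the next condition, and are equivalent to it if $k=\bar{\mathbb F}_p$:*

3. *Every simple $\mathcal H_{\mathbf q}$-module with central character $Ws$ has finite projective dimension.*

We do not prove (A3) for general $V$, and our proofs do not need it. They also use no classification of orbits.

The main step is in §2. If the Ext algebra of the Springer sheaf has finite global dimension, then the Springer sheaf generates a direct factor of the equivariant derived category. Finiteness of orbits and DL both follow from this.

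**Conventions.** Sheaves have coefficients in $\bar{\mathbb Q}_\ell\cong\mathbb C$, and functors are derived. We write $D_L$ for the bounded constructible equivariant derived category, and $\operatorname{Hom}^\bullet(K,K')=\bigoplus_n\operatorname{Hom}(K,K'[n])$. A simple perverse sheaf *occurs in* $K$ if some shift of it is a direct summand of $K$. Stabilizers are taken reduced. Inseparability is harmless, since $L/L_x\to Lx$ is a universal homeomorphism.

## 2. Finite global dimension and orthogonality

In this section $L$ is any connected reductive group, with maximal torus $T$ and Weyl group $W_L$, and $E$ is any finite-dimensional $L$-module.

For $\lambda\in X_*(T)_{\mathbb Q}$, let $E_\lambda$ be the sum of the weight spaces of $E$ whose weights are positive on $\lambda$. Call $\lambda$ *generic* if no root of $L$ and no nonzero weight of $E$ vanishes on it. For generic $\lambda$, let $B_\lambda\subset L$ be the Borel subgroup whose roots are positive on $\lambda$, and put
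$$\mu_\lambda:Y_\lambda=L\times^{B_\lambda}E_\lambda\to E,\qquad S_\lambda=\mu_{\lambda*}\mathbb C .$$
These depend only on the chamber of $\lambda$, and $Y_{w\lambda}\cong Y_\lambda$ over $E$ for $w\in W_L$. The null cone
$$\mathcal N=\mathcal N(L,E)=\bigcup_\lambda L\cdot E_\lambda$$
is closed.

Let $S$ be a finite direct sum of complexes $S_\lambda$ in which every $W_L$-orbit of chambers is represented. Let $\mathcal F_x$ be the disjoint union of the corresponding fibres $\mu_\lambda^{-1}(x)$. By the decomposition theorem, $S$ is semisimple. Let $\Sigma$ be the finite set of simple perverse sheaves occurring in $S$. It is stable under Verdier duality. Put
$$R=H_L^*(pt),\qquad \mathsf A=\operatorname{Hom}^\bullet(S,S),\qquad M(K)=\operatorname{Hom}^\bullet(S,K).$$
The algebra $\mathsf A$ and the graded right $\mathsf A$-modules $M(K)$ are finitely generated over $R$. Call $K\in D_L(E)$ *null* if $M(K)=0$.

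Let $\Pi$ be the set of $L$-classes of pairs $(x,\rho)$ with $\rho\in\operatorname{Irr}\pi_0(L_x)$ and $H_*(\mathcal F_x)_\rho\ne0$. We consider two properties of $(L,E)$. Neither depends on the choice of $S$.

* **(O)** Every simple $L$-equivariant perverse sheaf on $\mathcal N$ lies in $\Sigma$ or is null.
* **(DL)** The map $(x,\rho)\mapsto IC(Lx,\rho)$ is a bijection $\Pi\to\Sigma$.

We have $(x,1)\in\Pi$ for every $x\in\mathcal N$. So if $\Pi$ is finite, then $\mathcal N$ has finitely many orbits. In that case every member of $\Sigma$ has the form $IC(Lx,\rho)$, and taking the stalk of its dual shows that $(x,\rho)\in\Pi$. Thus (DL) is equivalent to $|\Pi|=|\Sigma|$. It is also equivalent to the assertion that $IC(Lx,\rho)\in\Sigma$ for all $(x,\rho)\in\Pi$.

**Lemma 2.1.** *For generic $\lambda$ we have $\mathcal N\cap(E^T\oplus E_\lambda)=E_\lambda$.*

*Proof.* Since $\mathcal N$ is closed and $T$-stable, it suffices to show that $\mathcal N\cap E^T=0$. For $x\in\mathcal N\cap E^T$, some fibre $\mu_\eta^{-1}(x)$ is a nonempty closed $T$-stable subset of $L/B_\eta$. It therefore contains a point $wB_\eta$. Hence $x\in E_{w\eta}\cap E^T=0$. ∎

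**Lemma 2.2.** *If $K\in D_L(\mathcal N)$ is null, then $\operatorname{Hom}^\bullet(K,S)=0$.*

*Proof.* Let $i_\lambda:E_\lambda\to E$ be the inclusion. By adjunction and the induction equivalence, $\operatorname{Hom}^\bullet(S_\lambda,K)$ is a shift of $H_T^*(E_\lambda,i_\lambda^!K)$. This vanishes if and only if $H^*(E_\lambda,i^!_\lambda K)$ vanishes, because the lowest nonzero cohomology group survives in equivariant cohomology. By Verdier duality, $\operatorname{Hom}^\bullet(K,S_{-\lambda})$ vanishes if and only if $H_c^*(E_{-\lambda},i_{-\lambda}^*K)$ vanishes.

We use Braden's theorem [Br, Theorem 1 and §5]. Let $\mathbb G_m$ act linearly on $E=E^-\oplus E^0\oplus E^+$, decomposed by the sign of the weights. Let $i^\pm:E^0\oplus E^\pm\to E$ be the inclusions and $p^\pm:E^0\oplus E^\pm\to E^0$ the projections. The theorem states that, for equivariant $K$,
$$p^+_*(i^+)^!K\cong p^-_!(i^-)^*K.$$

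Apply this to a positive integral multiple of $\lambda$. By Lemma 2.1 both sides are supported at $0$, and we obtain
$$H^*(E_\lambda,i_\lambda^!K)\cong H^*_c(E_{-\lambda},i_{-\lambda}^*K).$$
The lemma follows, since $\lambda\mapsto-\lambda$ permutes the generic elements. ∎

Let $\mathcal D_S\subset D_L(\mathcal N)$ consist of the complexes all of whose perverse composition factors lie in $\Sigma$. By Lemma 2.2 there are no nonzero morphisms, in either direction, between $\mathcal D_S$ and the null objects of $D_L(\mathcal N)$.

Call $K\in D_L(\mathcal N)$ *split* if it is the direct sum of an object of $\mathcal D_S$ and a null object. By this orthogonality, the split objects form a triangulated subcategory. Hence (O) holds if and only if every object is split.

**Proposition 2.3.** *If $\mathsf A$ has finite graded global dimension, then (O) holds.*

*Proof.* Let $Q$ be a direct summand of a finite sum of shifts of $S$. Then
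$$\operatorname{Hom}(Q,K)=\operatorname{Hom}_{\mathsf A}(M(Q),M(K)).$$
Since idempotents split in $D_L(\mathcal N)$, every finitely generated graded projective module has the form $M(Q)$.

We show that $K$ is split by induction on the projective dimension of $M(K)$. If $M(K)$ is projective, choose $Q\to K$ inducing an isomorphism under $M$. Its cone is null, so $K$ is split.

Otherwise choose $Q\to K$ inducing a surjection, and complete it to a triangle $K_1\to Q\to K\to K_1[1]$. The sequence
$$0\to M(K_1)\to M(Q)\to M(K)\to0$$
is exact. By induction $K_1$ is split, and hence so is $K$. ∎

**Proposition 2.4.** *(O) implies (DL). In particular, it implies that $\mathcal N$ has finitely many orbits.*

*Proof.* Let $j:Lx\to\mathcal N$ be the inclusion of an orbit. Equivariant local systems on $Lx$ are representations of $\pi_0(L_x)$, so they are semisimple. If $\mathcal L$ is an irreducible one, then $\operatorname{End}(j_*\mathcal L)=\mathbb C$. Thus $j_*\mathcal L$ is indecomposable, and it either lies in $\mathcal D_S$ or is null. Call $\mathcal L$ *good* or *bad* accordingly. For $\mathcal L$ good and $\mathcal L'$ bad,
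$$\operatorname{Hom}^\bullet(\mathcal L,\mathcal L')=\operatorname{Hom}^\bullet(j_*\mathcal L,j_*\mathcal L')=0.$$

Put $C=j^*S$. Suppose that some cohomology sheaf $\mathcal H^nC$ has a bad summand $\mathcal L'$, and take $n$ maximal with this property. Then $\operatorname{Hom}^\bullet(\tau^{>n}C,\mathcal L')=0$. Therefore
$$\operatorname{Hom}(S,j_*\mathcal L'[-n])=\operatorname{Hom}(\tau^{\le n}C,\mathcal L'[-n])=\operatorname{Hom}(\mathcal H^nC,\mathcal L')\neq0.$$
This contradicts the nullity of $j_*\mathcal L'$.

So every $\rho$ occurring in $H^*(\mathcal F_x)$ is good. As $IC(Lx,\rho)$ is a perverse composition factor of $j_*\rho$, it lies in $\Sigma$. By duality, the same holds for every $\rho$ occurring in $H_*(\mathcal F_x)$. ∎

Hyperbolic localization and orthogonal decompositions were used on the classical nilcone in [Ac, RR], and the use of indecomposability follows [RR]. Proposition 2.3 is analogous to an argument of Bezrukavnikov for spherical subalgebras, recorded in [Et].

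## 3. Bases of the Ext groups

We need slightly more generality for §6. Let $\hat L=L\times\mathbb G_m$ act on $E$, extending the action of $L$. The factor $\mathbb G_m$ may act trivially. Put $\hat T=T\times\mathbb G_m$, and write $\deg\lambda$ for the $\mathbb G_m$-component of $\lambda\in X_*(\hat T)_{\mathbb Q}$. For $\lambda$ generic with respect to $(\hat L,E)$, define $B_\lambda\subset L$, $E_\lambda$, $Y_\lambda$ and $S_\lambda\in D_L(E)$ as before. The set $\Sigma$ still refers to $(L,E)$.

Put $Z(\lambda,\lambda')=Y_\lambda\times_EY_{\lambda'}$. The equivariant form of [CG, §8.6] identifies $\operatorname{Hom}^\bullet(S_{\lambda'},S_\lambda)$ with the Borel–Moore homology $H_*^L(Z(\lambda,\lambda'))$. Composition and the action on cohomology are given by convolution.

Let $O(\lambda,\lambda')$ be the $L$-orbit of the pair of Borel subgroups $(B_\lambda,B_{\lambda'})$. The part of $Z(\lambda,\lambda')$ over this orbit is the *cell*
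$$Z^\circ(\lambda,\lambda')=L\times^{B_\lambda\cap B_{\lambda'}}(E_\lambda\cap E_{\lambda'}),$$
and $Z(\lambda,\lambda')=\bigsqcup_{w\in W_L}Z^\circ(\lambda,w\lambda')$.

A *leading class* for $(\lambda,\lambda')$ is a homogeneous class supported over $\overline{O(\lambda,\lambda')}$ that restricts to the fundamental class of this cell. The equivariant homology of each cell is even, and is free of rank one over $H_L^*(Y_\lambda)$. So any choice of leading classes for the pairs $(\lambda,w\lambda')$ is an $H^*_L(Y_\lambda)$-basis of $H^L_*(Z(\lambda,\lambda'))$.

The next lemma is a form of the straight-line bases of [We].

**Lemma 3.1.** *Let $\eta$ be a generic point of the segment $[\lambda,\lambda']$. The convolution of leading classes for $(\lambda,\eta)$ and $(\eta,\lambda')$ is a leading class for $(\lambda,\lambda')$.*

*Proof.* A linear form changes sign at most once on the segment. Applied to the roots, this shows that the lengths of the relative positions of $(B_\lambda,B_\eta)$ and $(B_\eta,B_{\lambda'})$ add. So the convolution is supported over $\overline{O(\lambda,\lambda')}$. Over $O(\lambda,\lambda')$ only the two open cells contribute. Moreover, the fibre product of $O(\lambda,\eta)$ and $O(\eta,\lambda')$ over the middle flag variety maps isomorphically to $O(\lambda,\lambda')$.

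Applied to the weights, the same observation gives
$$E_\lambda\cap E_{\lambda'}\subset E_\eta=(E_\lambda\cap E_\eta)+(E_\eta\cap E_{\lambda'}).$$
Both cells are smooth over the middle flag variety, so the equality shows that their maps to $Y_\eta$ are transverse. The inclusion shows that their fibre product maps isomorphically to $Z^\circ(\lambda,\lambda')$. ∎

**Corollary 3.2.** *Assume $E^T=E^{\hat T}$. If a simple perverse sheaf $F$ occurs in both $S_\lambda$ and $S_{\lambda'}$, where $\deg\lambda>0>\deg\lambda'$, then $F\in\Sigma$.*

*Proof.* No root or nonzero weight vanishes identically on the hyperplane $\deg=0$. After moving $\lambda$ within its chamber, we may therefore assume that each segment $[\lambda,w\lambda']$ meets this hyperplane in a generic point $\eta_w$. By Lemma 3.1, every morphism $S_{\lambda'}\to S_\lambda[n]$ is a sum of morphisms factoring through shifts of the $S_{\eta_w}$. The same is then true of $\mathrm{id}_F$. Since $\operatorname{End}(F)=\mathbb C$, the sheaf $F$ occurs in some $S_{\eta_w}$. ∎

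## 4. The Ext algebra of a rooted representation

Now take $(L,E)=(G^a,V^a)$. We assume that the stabilizer of $s$ in $W$ is $W_L$. This holds when the derived group is simply connected, by Steinberg's connectedness theorem [St]. It holds for every $G$ when $s=1$.

Choose $\lambda_0$ positive on $\Phi^-$. Then
$$\tilde V^a=\bigsqcup_{w\in W_L\backslash W}Y_{w\lambda_0}.$$
Every chamber for $(L,E)$ contains a Weyl chamber of $G$. So we may take $S=S^a$ in §2. Then $\mathcal F_x=\mathcal B^a_x$, and (DL) says exactly that DL holds at $a$.

Index the component $Y_{w\lambda_0}$ by $t=w^{-1}s$. With $\mathsf P=\operatorname{Sym}(X\otimes\mathbb C)$ we have
$$\mathsf M:=H_L^*(\tilde V^a)=\bigoplus_{t\in Ws}\mathsf Pe_t,$$
where $\chi\in X$ stands for the first Chern class of $G\times^B\chi$. Let $W$ act by $w(fe_t)=w(f)e_{wt}$. Then $R=\mathsf M^W$.

For a simple root $\alpha$ and $t\in Ws$, put $\epsilon=1$ if $\alpha(t)=q_\alpha$, and $\epsilon=0$ otherwise. Let $\partial_\alpha=\alpha^{-1}(1-s_\alpha)$, and define operators on $\mathsf M$ by
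$$\sigma_{\alpha,t}=\begin{cases}s_\alpha\,\alpha^\epsilon e_t&\text{if }\alpha(t)\ne1,\\ \alpha^\epsilon\partial_\alpha e_t&\text{if }\alpha(t)=1.\end{cases}$$

**Proposition 4.1.** *The algebra $\mathsf A$ acts faithfully on $\mathsf M$. It is generated by the multiplication operators and the $\sigma_{\alpha,t}$.*

*Proof.* Let $t=w^{-1}s$, $\lambda=w\lambda_0$ and $\lambda'=ws_\alpha\lambda_0$. We first show that the class of $\overline{Z^\circ(\lambda',\lambda)}$ acts as $\pm\sigma_{\alpha,t}$. The quotient $E_{\lambda'}/(E_\lambda\cap E_{\lambda'})$ is $E\cap V_{w\alpha}$, which has dimension $\epsilon$.

If $\alpha(t)\ne1$, then $B_\lambda=B_{\lambda'}$. The operator is restriction to the common subbundle, followed by push-forward. This multiplies by $\alpha^\epsilon$. The change of indexing from $w$ to $ws_\alpha$ contributes $s_\alpha$.

If $\alpha(t)=1$, then $B_\lambda$ and $B_{\lambda'}$ generate a parabolic subgroup $P$ of semisimple rank one. It stabilizes $E_\lambda\cap E_{\lambda'}=E_{\lambda+\lambda'}$. The closure of the cell is
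$$L\times^P\big(P/B_{\lambda'}\times P/B_\lambda\times(E_\lambda\cap E_{\lambda'})\big).$$
Integration over $P/B_\lambda$ gives $\pm\partial_\alpha$, and push-forward multiplies by $\pm\alpha^\epsilon$.

For $y\in W$, join the Weyl chambers of $wy^{-1}\lambda_0$ and $w\lambda_0$ by a segment that crosses the root hyperplanes of $G$ one at a time. This gives a reduced expression of $y$. By Lemma 3.1, the corresponding product of the classes above is a leading class for $(wy^{-1}\lambda_0,w\lambda_0)$. As $y$ varies, these pairs index the cells of $\tilde V^a\times_EY_{w\lambda_0}$. So the products form a $\mathsf P$-basis of $\mathsf Ae_t$, which proves generation.

The product attached to $y$ acts as $\sum_{z\le y}f_z\,z\,e_t$, with $f_z\in\operatorname{Frac}\mathsf P$ and $f_y\neq0$. Distinct field automorphisms are linearly independent, so the action is faithful. ∎

**Proof of Theorem A.** Take $s=1$ and all $q_i=1$, so that $(L,E)=(G,V)$. Then $\sigma_{\alpha,1}=1-s_\alpha$, and Proposition 4.1 gives $\mathsf A=\mathsf P\rtimes W$. This algebra has finite global dimension. Propositions 2.3 and 2.4 give finiteness of orbits and the bijection $\Pi\cong\Sigma$.

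Every cell of $Z(\lambda_0,\lambda_0)$ has dimension $|\Phi|$. Hence
$$\dim Gx+2\dim\mathcal B_x\le|\Phi|,$$
and $S[|\Phi|]$ is perverse. Its endomorphism algebra is $\mathsf A^0=\mathbb CW$, so $\Sigma\cong\operatorname{Irr}W$. Finally, $IC(Gx,1)$ is a summand of $S[|\Phi|]$. Thus $H^{|\Phi|-\dim Gx}(\mathcal B_x)\ne0$, which gives the reverse inequality. ∎

We next compare $\mathsf A$ with $\mathcal H_{\mathbf q}$, in the manner of [L1, VV]. Let $\mathcal Z=\mathbb C[X]^W$ be the centre of $\mathcal H_{\mathbf q}$, and $\hat{\mathcal Z}$ its completion at $Ws$. Let $\hat R$ be the completion of $R$ at its augmentation ideal $R_+$.

**Proposition 4.2.** *There are compatible isomorphisms $\hat{\mathcal Z}\cong\hat R$ and $\mathcal H_{\mathbf q}\otimes_{\mathcal Z}\hat{\mathcal Z}\cong\mathsf A\otimes_R\hat R$.*

*Proof.* Consider the module $\mathbb C[X]$ induced from the character $T_\alpha\mapsto-1$ of the finite Hecke algebra. On it,
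$$q_\alpha-T_\alpha=(1+s_\alpha)g_\alpha,\qquad g_\alpha=\frac{\theta_\alpha-q_\alpha}{\theta_\alpha-1}.$$
Since $g_\alpha\ne0$, the triangularity argument above shows that this module is faithful.

The map $\theta_\chi\mapsto\sum_t\chi(t)\exp(\chi)e_t$ gives a $W$-equivariant isomorphism
$$\mathbb C[X]\otimes_{\mathcal Z}\hat{\mathcal Z}\cong\hat{\mathsf M}:=\mathsf M\otimes_R\hat R.$$
Taking invariants gives $\hat{\mathcal Z}\cong\hat R$. By flatness of completion, both completed algebras embed in $\operatorname{End}_{\hat R}\hat{\mathsf M}$. Both contain all multiplication operators, so it remains to compare the other generators.

If $\alpha(t)\ne1$, then $g_\alpha e_t$ is $\alpha^\epsilon e_t$ times a unit, and
$$(1+s_\alpha)\alpha^\epsilon e_t=\alpha^\epsilon e_t+\sigma_{\alpha,t}.$$
If $\alpha(t)=1$, then $g_\alpha e_t$ is $\alpha^{\epsilon-1}e_t$ times a unit. In this case $(1+s_\alpha)\alpha^{\epsilon-1}e_t$ equals $\sigma_{\alpha,t}$ for $\epsilon=0$, and $2e_t-\sigma_{\alpha,t}$ for $\epsilon=1$. So the two subalgebras coincide. ∎

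The algebra $\mathsf A$ is graded Morita equivalent to $\bigoplus_{F,F'\in\Sigma}\operatorname{Hom}^\bullet(F,F')$. The latter is non-negatively graded, with degree zero part $\mathbb C^\Sigma$. Hence $\Sigma$ indexes the simple $\mathsf A/R_+\mathsf A$-modules. By Proposition 4.2, these are the simple $\mathcal H_{\mathbf q}$-modules with central character $Ws$.

Ext groups between these simple modules are unchanged by completion. We also use a standard fact about an algebra that is finite over a central noetherian subring which is local, or connected graded. Its (graded) global dimension, on either side, is the supremum of the degrees of nonzero Ext groups between its simple (graded) modules. This gives:

**Corollary 4.3.** *Condition (3) of Theorem D holds if and only if $\mathsf A$ has finite graded global dimension. In particular, it implies (O) and DL at $a$.*

## 5. Parahoric subalgebras

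**Proposition 5.1.** *Every simple $\mathcal H_{\mathbf q}$-module has finite projective dimension if and only if all finite parahoric subalgebras are semisimple.*

The argument uses a familiar resolution; compare [OS] for positive parameters.

*Proof.* Let $\mathcal H'$ be a Hecke algebra of an infinite Coxeter group $W'$ with finite generating set $\Delta$, and let $N$ be an $\mathcal H'$-module. The natural surjections, with the usual signs, form a complex with terms
$$C^n=\bigoplus_{J\subset\Delta,\ |J|=n}\mathcal H'\otimes_{\mathcal H_J}N.$$
Its last term is $N$.

The $J$-summand is $\bigoplus T_w\otimes N$, summed over those $w$ whose ascent set $\{r\in\Delta:\ell(wr)>\ell(w)\}$ contains $J$. Filter the complex by $\ell(w)$. In the associated graded complex, each $w$ contributes $N$ tensored with the augmented cochain complex of the simplex on its ascent set. That set is nonempty because $W'$ is infinite. So $C^\bullet$ is exact.

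Induction is exact and preserves projectives. Hence $\mathcal H'$ has finite global dimension if all $\mathcal H_J$ with $J\ne\Delta$ do.

Now suppose that the finite parahoric subalgebras are semisimple. By induction on $|\Delta|$, the Hecke algebra of $W\ltimes\mathbb Z\Phi$ has finite global dimension. The algebra $\mathcal H_{\mathbf q}$ is its crossed product with the finitely generated abelian group $X/\mathbb Z\Phi$ [L1, §3]. So $\mathcal H_{\mathbf q}$ has finite global dimension [MR, 7.5.3 and 7.5.6].

Conversely, suppose that all simple modules have finite projective dimension. Then the localization of $\mathcal H_{\mathbf q}$ at each maximal ideal of $\mathcal Z$ has finite global dimension. For a finitely generated module, the loci where its $n$-th syzygy is projective therefore form an increasing open cover of $\operatorname{Spec}\mathcal Z$. So the module has finite projective dimension.

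Apply this to $\mathcal H_{\mathbf q}\otimes_{\mathcal H_J}N$, where $N$ is a simple module of a finite parahoric subalgebra $\mathcal H_J$. The algebra $\mathcal H_{\mathbf q}$ is free over $\mathcal H_J$ and contains it as a bimodule summand. Hence $N$ has finite projective dimension over $\mathcal H_J$. As $\mathcal H_J$ is a symmetric algebra, $N$ is projective. ∎

We recall the known semisimplicity criteria for finite Hecke algebras over $\mathbb C$. See [GU] for the first row, [DJ] for the second, and the Schur elements in [GP, Chapters 8 and 11] for the last two. The algebra is semisimple exactly when the listed expression is nonzero.

| Type and parameters | Expression |
|---|---|
| $A,D,E$; parameter $u$ | the Poincaré polynomial at $u$ |
| $B_n$; $u$ on $A_{n-1}$, $v$ on the last node | $[2]_u\cdots[n]_u\prod_{i=1-n}^{n-1}(1+u^iv)$ |
| $G_2$; $u,v$ | $[2]_u[2]_v[3]_{uv}[3]_{u/v}$ |
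| $F_4$; $u,v$ | $[6]_u[6]_v\prod_\pm(1+u^2v^{\pm1})(1+uv^{\pm2})(1+u^2v^{\pm2})(1+u^3v^{\pm3})$ |

If one of these expressions vanishes, then some monomial in the parameters is a root of unity other than $1$. Combining this with Proposition 5.1 and Corollary 4.3 gives the first part of Theorem B, in the following form.

**Corollary 5.2.** *Suppose that all finite parahoric subalgebras are semisimple, as is the case when $\langle q_i\rangle$ is torsion-free. Then (O) and (DL) hold for $(G^a,V^a)$ for every $s$.*

## 6. The criterion by finiteness of orbits

Let $a$ be arbitrary and $(L,E)=(G^a,V^a)$. We prove that (DL) implies condition (2) of Theorem D, and that (2) implies (O).

The group $\langle q_i\rangle$ is isomorphic to $\mathbb Z^r\times\mathbb Z/n$ for some $r\geq 0$ and $n\geq1$. Choose integers $m_i$ lifting the $\mathbb Z/n$-components of the $q_i$, with $m_i=0$ if $q_i=1$ and $m_i>0$ otherwise. Let the second factor of $\hat L=L\times\mathbb G_m$ act on $E\cap V_i$ with weight $m_i$. Then $E^T=E^{\hat T}$, and
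$$\hat{\mathcal N}:=\mathcal N(\hat L,E)=\mathcal N'\times E''.$$
Here the inclusion $\subset$ follows by projecting to $E'$, and $\supset$ follows by using cocharacters of large degree.

**Proposition 6.1.** *If (DL) holds, then $\hat{\mathcal N}=\mathcal N$. Hence $L$ has finitely many orbits on $\hat{\mathcal N}$.*

*Proof.* By (DL), the skyscraper sheaf at $0$ occurs in some $S_\lambda$ with $\deg\lambda=0$. So the map from the costalk of $S_\lambda$ at $0$ to its stalk is nonzero on ordinary cohomology. This map is multiplication by the Euler class of $Y_\lambda\to L/B_\lambda$, so that class is nonzero.

Consider the homogeneous vector bundle on $L/B_{-\lambda}$ with fibre $E/(E^T\oplus E_{-\lambda})$. It has the same pullback to $L/T$ as $Y_\lambda$, so its Euler class is nonzero too. The section defined by any $x\in E$ therefore has a zero. Thus
$$E=L\cdot(E^T\oplus E_{-\lambda}).$$
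Lemma 2.1, applied to $\hat L$, now gives $\hat{\mathcal N}=L\cdot E_{-\lambda}\subset\mathcal N$. The other inclusion is clear. ∎

For $\nu\in X_*(\hat T)$ with $\deg\nu\ne0$, let $L^\nu$ and $E^\nu$ be the fixed loci. Let $P_\nu\subset L$ be the parabolic subgroup whose roots are non-negative on $\nu$. Define
$$\operatorname{Ind}_\nu:D_{L^\nu}(E^\nu)\to D_L(E)$$
by pulling back to $L\times^{P_\nu}(E^\nu\oplus E_\nu)$ and pushing forward along the proper map to $E$. This is an analogue of the spiral induction of [LY]. A superscript $\nu$ will denote the objects of §2 for the pair $(L^\nu,E^\nu)$.

**Lemma 6.2.**

1. *The pair $(L^\nu,E^\nu)$ satisfies (O).*
2. *We have $\mathcal N^\nu=\hat{\mathcal N}\cap E^\nu$.*
3. *We have $\operatorname{Ind}_\nu S^\nu_\lambda\cong S_{N\nu+\lambda}$ for $N\gg0$, and $\operatorname{Ind}_\nu$ maps $D_{L^\nu}(\mathcal N^\nu)$ into $D_L(\hat{\mathcal N})$.*
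4. *The functor $\operatorname{Ind}_\nu$ maps null objects to null objects.*

*Proof.* (1) Write $\nu=(\gamma,d)$. Choose $z\in\mathbb C^\times$ such that no nonzero power of $z$ lies in the group generated by the $q_i$ and the $\chi(s)$. Then $(L^\nu,E^\nu)=(G^{a'},V^{a'})$ for
$$a'=\big(s\gamma(z),(q_iz^{dm_i})_i\big).$$
Suppose that $\prod_i(q_iz^{dm_i})^{c_i}$ has finite order. Then $\sum c_im_i=0$. So this element equals $\prod q_i^{c_i}$, which is torsion and has trivial $\mathbb Z/n$-component. It is therefore $1$. Thus the parameters of $a'$ generate a torsion-free group, and Corollary 5.2 applies.

(2) The inclusion $\subset$ is clear. Let $x\in\hat{\mathcal N}\cap E^\nu$. Some fibre $\mu_\eta^{-1}(x)$ is nonempty, so it contains a $\nu$-fixed point $gwB_\eta$ with $g\in L^\nu$. Then $g^{-1}x\in E^\nu\cap E_{w\eta}$. Subtracting a rational multiple of $\nu$ from $w\eta$ makes its degree zero and does not change this subspace. So $x\in\mathcal N^\nu$.

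(3) For $N\gg0$, the group $B_{N\nu+\lambda}$ is the preimage of $B^\nu_\lambda$ in $P_\nu$, and $E_{N\nu+\lambda}=(E^\nu)_\lambda\oplus E_\nu$. Both claims follow.

(4) Up to shift, $\operatorname{Ind}_\nu$ has left adjoint $p_!i^*$, where $i$ and $p$ are the maps from $E^\nu\oplus E_\nu$ to $E$ and $E^\nu$. Let $\lambda$ be generic of degree zero. Stratify $\mu_\lambda^{-1}(E^\nu\oplus E_\nu)$ by the $P_\nu$-orbits on $L/B_\lambda$. The strata are
$$P_\nu\times^{P_\nu\cap B_{w\lambda}}\big(E_{w\lambda}\cap(E^\nu\oplus E_\nu)\big),$$
and each is an iterated affine space bundle over $Y^\nu_{w\lambda}$. So $p_!i^*S_\lambda$ is an iterated extension of shifts of the $S^\nu_{w\lambda}$. The claim follows by adjunction. ∎

The proof of the next lemma is modelled on the induction arguments of [BDK].

**Lemma 6.3.** *Suppose that $L$ has finitely many orbits on $\hat{\mathcal N}$, and fix a sign. Then $\mathsf K=K_0(D_L(\hat{\mathcal N}))\otimes\mathbb Q$ is spanned by classes $[\operatorname{Ind}_\nu K]$ with $K\in D_{L^\nu}(\mathcal N^\nu)$ and $\deg\nu$ of that sign.*

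*Proof.* A *flat* is an intersection in $X_*(\hat T)_{\mathbb Q}$ of kernels of roots of $L$ and weights of $E$. We include the whole space, and we consider only flats on which $\deg$ is not identically zero.

For such a flat $\mathfrak f$, choose an integral $\nu_{\mathfrak f}\in\mathfrak f$ that lies in no smaller flat and has degree of the given sign. The pair $(L^{\nu_{\mathfrak f}},E^{\nu_{\mathfrak f}})$ depends only on $\mathfrak f$. Let $r_{\mathfrak f}$ be ordinary restriction from $\mathsf K$ to the rational Grothendieck group of $D_{L^{\nu_{\mathfrak f}}}(\mathcal N^{\nu_{\mathfrak f}})$.

All the spaces involved have finitely many orbits. So a class is determined by the traces of elements of stabilizers on its stalks.

*Step 1: the maps $r_{\mathfrak f}$ are jointly injective.* Let $x\in\hat{\mathcal N}$ and $g\in L_x$. The connected group $\mathbb G_m$ preserves each of the finitely many $L$-orbits. Hence a maximal torus $C$ of $\hat L_x$ surjects onto $\mathbb G_m$, and $\hat L_x^\circ=L_x^\circ C$.

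After changing $g$ within its component of $L_x$, we may therefore assume that $g$ normalizes $C$. It acts on $X_*(C)$ with finite order and preserves degrees. Summing a cocharacter of positive degree over its $g$-orbit gives a cocharacter $\nu$ of positive degree that fixes $x$ and commutes with $g$.

After conjugating by $L$, we may assume $\nu\in X_*(\hat T)$. The trace of $g$ at $x$ can then be read off from $r_{\mathfrak f}$, where $\mathfrak f$ is the smallest flat containing $\nu$.

*Step 2: a Mackey formula.* Put $\nu=\nu_{\mathfrak f}$ and $\xi=\nu_{\mathfrak f'}$, and let $K\in D_{L^\nu}(\mathcal N^\nu)$. A power of the extra $\mathbb G_m$-action on $E^\nu$ agrees with a central cocharacter of $L^\nu$. So, after replacing $\xi$ by a multiple, the pullback of $K$ to $L\times^{P_\nu}(E^\nu\oplus E_\nu)$ is equivariant for $L^\xi\times\mathbb G_m$, where $\mathbb G_m$ acts through $\xi$.

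When computing $r_{\mathfrak f'}[\operatorname{Ind}_\nu K]$, we may replace each fibre by its $\xi$-fixed locus. Indeed, on the complement the compactly supported $\mathbb G_m$-equivariant cohomology is finite-dimensional. The Gysin sequence then shows that the complement contributes zero to every trace.

The $\xi$-fixed locus of $L\times^{P_\nu}(E^\nu\oplus E_\nu)$ is
$$\bigsqcup_{w\in W_{L^\xi}\backslash W_L/W_{L^\nu}}L^\xi\times^{L^\xi\cap P_{w\nu}}\big(E^\xi\cap(E^{w\nu}\oplus E_{w\nu})\big).$$
Thus, for $f\in\mathsf K$, the class $r_{\mathfrak f'}\operatorname{Ind}_\nu r_{\mathfrak f}f$ is a sum of terms indexed by these double cosets. The $w$-term depends linearly on $r_{\mathfrak f''}f$, where $\mathfrak f''$ is the smallest flat containing $\mathfrak f'$ and $w\mathfrak f$. If $w\mathfrak f=\mathfrak f'$, this term is $r_{\mathfrak f'}f$.

*Step 3: induction on the dimension of flats.* Let $\mathsf K_d$ consist of the classes killed by all $r_{\mathfrak f}$ with $\dim\mathfrak f>d$. Then $\mathsf K_d=\mathsf K$ for large $d$, and $\mathsf K_0=0$ by Step 1.

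Let $f\in\mathsf K_d$, and let $\dim\mathfrak f=d\le\dim\mathfrak f'$. By Step 2,
$$r_{\mathfrak f'}\operatorname{Ind}_{\nu_{\mathfrak f}}r_{\mathfrak f}f=\begin{cases}n_{\mathfrak f}\,r_{\mathfrak f'}f&\text{if }\mathfrak f'\in W_L\mathfrak f,\\0&\text{otherwise,}\end{cases}$$
where $n_{\mathfrak f}=[\operatorname{Stab}_{W_L}(\mathfrak f):W_{L^{\nu_{\mathfrak f}}}]$. Summing over representatives of the $W_L$-orbits of $d$-dimensional flats, we get
$$f-\sum_{\mathfrak f}n_{\mathfrak f}^{-1}\operatorname{Ind}_{\nu_{\mathfrak f}}r_{\mathfrak f}f\in\mathsf K_{d-1}.$$
The lemma follows by induction on $d$. ∎

**Proposition 6.4.** *If $L$ has finitely many orbits on $\hat{\mathcal N}$, then (O) holds.*

*Proof.* Let $F$ be a simple perverse sheaf on $\mathcal N$ that is not null, and fix a sign. By Lemma 6.3, $F$ is a composition factor of some $\operatorname{Ind}_\nu F'$, where $F'$ is simple on $\mathcal N^\nu$ and $\deg\nu$ has that sign. The sheaf $F'$ is the IC complex of a local system with finite monodromy. So $F$ occurs in $\operatorname{Ind}_\nu F'$, by the decomposition theorem.

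By Lemma 6.2(4), $F'$ is not null. By parts (1) and (3) of that lemma, $F$ occurs in some $S_{N\nu+\lambda}$. This holds for both signs of the degree, so $F\in\Sigma$ by Corollary 3.2. ∎

Together with Proposition 2.4, this shows that (O) and conditions (1) and (2) of Theorem D are all equivalent.

## 7. Necessity of finite global dimension

The next result is related to Kato's theorem on extension algebras [K2], but it does not assume pointwise purity.

**Proposition 7.1.** *Let $k=\bar{\mathbb F}_p$. If (O) holds, then $\mathsf A$ has finite graded global dimension.*

*Proof.* By Proposition 2.4, $\mathcal N$ has finitely many orbits. Choose a finite field $\mathbb F$ over which all the data are defined, including orbit representatives $x$ and the members of $\Sigma$. We may assume that $T$ is split and that each $L_x(\mathbb F)$ surjects onto $\pi_0(L_x)$. We use mixed complexes on $[\mathcal N/L]$ [BBD, §5; Su]. The modules $M(K)$ are still computed over $k$, and now carry a Frobenius action.

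*Claim.* For mixed $K$, the module $M(K)$ has a finite filtration whose graded pieces are the homology modules of a bounded complex of finitely generated graded projective $\mathsf A$-modules, up to grading shifts.

By perverse truncation and the weight filtration, $K$ is an iterated extension of pure complexes. If $K'$ and $K''$ are pure of weights $d'>d''$, then $\operatorname{Hom}(K'',K'[1])=0$ over $\mathbb F$ [BBD, 5.1.15]. We may therefore reorder the extension by weight. This gives a finite tower
$$0\to\cdots\to K_{\le d-1}\to K_{\le d}\to\cdots\to K$$
whose successive cones $K_d$ are pure of weight $d$.

Over $k$, each $K_d$ is semisimple. So $M(K_d)$ is projective, by (O). The cell decomposition of §3 shows that $\mathsf A^n$ is pure of weight $n$. Every simple constituent of $K_d$ is null or occurs in $S$, so $\operatorname{Hom}^n(S,K_d)$ is pure of weight $n+d$.

In the spectral sequence of the tower, the $r$-th differential maps a subquotient of $\operatorname{Hom}^n(S,K_d)$ to a subquotient of $\operatorname{Hom}^{n+1}(S,K_{d-r})$. By weights, it vanishes for $r\ge2$. The first page is thus the required complex, and the claim follows.

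For $F\in\Sigma$, let $N_F$ be the corresponding simple graded right $\mathsf A$-module. We show that $N_F$ has finite projective dimension, by descending induction on $\dim\operatorname{supp}F$.

Write $F=IC(Lx,\rho)$, and let $\pi:L\to\mathcal N$ be the map $g\mapsto gx$. The finite group $\Gamma=L_x(\mathbb F)$ acts on $\pi_*\mathbb C$. For every $K'$, adjunction gives a $\Gamma$-equivariant isomorphism
$$\operatorname{Hom}^\bullet(K',\pi_*\mathbb C)=H^*(K'_x)^*.$$
Choose a primitive idempotent $e\in\mathbb C\Gamma$ with $e\rho^*\ne0$, and put $K=e\,\pi_*\mathbb C$.

The module $M(K)$ is finite-dimensional. The multiplicity of $N_{F'}$ in it, counted over all shifts, is
$$\dim\operatorname{Hom}^\bullet(F',K)=\dim eH^*(F'_x)^*.$$
This is $1$ for $F'=F$. For $F'\neq F$ it is $0$ unless $\operatorname{supp}F'\supsetneq\operatorname{supp}F$.

By the claim, there is a bounded complex of projectives whose homology has exactly these composition factors. By induction, all of them except the single copy of $N_F$ have finite projective dimension. Hence so does $N_F$. ∎

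**Proof of Theorem D.** Conditions (1) and (2) are equivalent to (O), by §6. Condition (3) implies (O) by Corollary 4.3. Over $\bar{\mathbb F}_p$, the converse follows from Proposition 7.1 and Corollary 4.3. ∎

**Proof of Theorem B.** Sufficiency is Corollary 5.2. Necessity follows from Theorem D and Proposition 5.1. ∎

**Proof of Corollary C.** The linear part of the affine Coxeter generator of $W\ltimes\mathbb Z\Phi$ is the reflection in the highest short root. So this generator has parameter $q_1$.

For $F_4$, the affine diagram is a chain with parameters $q_1,q_1,q_1,q_2,q_2$. Its maximal finite subdiagrams have types
$$F_4,\qquad A_1\times B_3,\qquad A_2\times A_2,\qquad A_3\times A_1,\qquad B_4.$$
In the notation of the table in §5, the subdiagram $B_3$ has $(u,v)=(q_2,q_1)$, and $B_4$ has $(u,v)=(q_1,q_2)$. Beyond the factors for $F_4$, the table gives only $1+q_1^2$ and $1+q_1^{\pm3}q_2$.

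For $G_2$, the maximal finite subdiagrams are $G_2$, $A_1\times A_1$, and $A_2$ with parameter $q_1$. The only additional factor is $[3]_{q_1}$. Theorem B now gives both statements. ∎

**Example.** The condition for $F_4$ is not symmetric in the two parameters. If $q_2=\sqrt{-1}$ and $q_1$ is not a root of unity, then DL holds at every central character.

Now let $q_1=\sqrt{-1}$, with $q_2$ not a root of unity. Number the simple roots so that $\alpha_3,\alpha_4$ are short. Take $\alpha_2(s)=q_2$, $\alpha_3(s)=\alpha_4(s)=q_1$, and $\alpha_1(s)$ generic. Then $G^a=T$, and $V^a$ has the linearly dependent weights $\alpha_2,\alpha_3,\alpha_4$ and $\alpha_2+2\alpha_3+2\alpha_4$. There are infinitely many orbits, so DL fails.
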